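\documentclass[a4paper]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amssymb}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmS}{Theorem S}
\newtheorem*{thmP}{Theorem P}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
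\numberwithin{equation}{section}

\title[Permutation modules and Tate--Shafarevich groups]
{Permutation modules and large Tate--Shafarevich groups over fixed number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ we exhibit a number field of degree prime to $p$ over
which the Tate--Shafarevich groups of elliptic curves have unbounded
$p$-rank. We prove the same unboundedness over every number field of degree
$p$, and over every number field of degree divisible by $p$ whose Galois
closure has a soluble, symmetric or alternating Galois group. The results are
unconditional. They are instances of a single criterion on the permutation
module formed by the embeddings of the field.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a number field and $p$ a prime. The groups $\Sha(E/L)[p]$ are
expected to become arbitrarily large as $E$ runs over elliptic curves. For
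$L=\Q$ this is known when $p=2$ \cite{Bol,Kra}, $p=3$ \cite{Cas}, $p=5$
\cite{Fis} and $p=7,13$ \cite{Mat07}. For a general prime $p$, Matsuno
\cite{Mat09} proved it when $L/\Q$ is cyclic of degree $p$, and Ouyang and Xie
\cite{OX} have obtained unboundedness in fixed cyclic extensions of other
number fields.

This leaves open whether, for each $p$, unboundedness holds over at least one
field of degree prime to $p$. It also leaves open whether it holds over the
non-Galois fields of degree $p$. We answer both questions affirmatively. Here
is what this gives for the smallest prime that is missing from the above list.

\begin{theorem}\label{thm:eleven}
Let $\theta_1,\theta_2$ be two distinct roots of $x^{13}-x-1$, and let
$L=\Q(\theta_1+\theta_2,\theta_1\theta_2)$, a field of degree $78$. Then
$\dim_{\F_{11}}\Sha(E/L)[11]$ is unbounded as $E$ runs over the elliptic
curves over $\Q$. The same is true for $L=\Q(\sqrt[11]{2})$.
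\end{theorem}

\begin{remark}
The field is fixed throughout this paper. More is known when it may vary among
fields of bounded degree. See \cite{Klo,CS} for Tate--Shafarevich groups and
\cite{Bar,Ces} for Selmer groups.
\end{remark}

The overall plan of our proof is that of \cite{Mat09}, which builds on
\cite{Kra}. One makes the $p$-Selmer group large by giving $E$ many primes of
split multiplicative reduction with Tamagawa numbers divisible by $p$, and one
controls the Mordell--Weil rank by a $2$-descent and a sieve. In the cyclic
case the Selmer classes come from the ground field, and they satisfy the local
conditions over $L$ because the chosen primes are inert. If $p\nmid[L:\Q]$,
then no new Selmer classes can arise in this way, since above every place there
is one of local degree prime to $p$.

We make two changes. The Selmer classes are taken from an arbitrary submodule
of the permutation module of $L$, which need not belong to a subfield
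(Proposition \ref{prop:selmer}). The descent is carried out over an arbitrary
Galois extension of $\Q$ (Proposition \ref{prop:rank}).

\begin{definition}\label{def:unbounded}
Let $n\geq 2$. We say that $\Sha$ \emph{has unbounded $n$-rank over $L$} if for
every $r$ there are elliptic curves $E/\Q$, with infinitely many distinct
$j$-invariants, such that $\Sha(E/L)$ contains $(\Z/n\Z)^r$.
\end{definition}

\begin{thmC}
Let $m\geq3$ be odd. Let $\theta_1,\theta_2$ be distinct roots of a polynomial
of degree $m+2$ over $\Q$ with Galois group $S_{m+2}$, and put
$L=\Q(\theta_1+\theta_2,\theta_1\theta_2)$. Then $[L:\Q]=(m+1)(m+2)/2$ is
coprime to $m$, and $\Sha$ has unbounded $m$-rank over $L$.
\end{thmC}

\begin{thmD}
Let $p$ be a prime. Suppose that $L$ has subfields $K\subsetneq K'$ such that
$[K':K]$ is a power of $p$. Then $\Sha$ has unbounded $p$-rank over $L$. This
applies to every field of degree $p^e>1$. It also applies to every field of
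degree divisible by $p$ that is Galois over $\Q$ or has soluble Galois closure.
\end{thmD}

\begin{thmS}
Let $L$ be a field of degree $n$ whose Galois closure has group $S_n$ or $A_n$,
and let $m$ be the largest odd divisor of $n$. Then $\Sha$ has unbounded
$2m$-rank over $L$. In particular, it has unbounded $p$-rank for every prime
$p\mid n$.
\end{thmS}

\begin{remark}
The polynomial $x^n-x-1$ has Galois group $S_n$ for every $n\geq2$ \cite{Osa},
so Theorem C provides an explicit field for every odd $m$. For $p=2$ the field
$\Q$ already has degree prime to $p$. Theorem \ref{thm:eleven} follows from
Theorem C with $m=11$ and Theorem D with $p=11$.
\end{remark}

All three theorems come from a condition on permutation modules. Let $F/\Q$ be
a finite Galois extension containing $L$, with group $G$, and let
$X=\Hom(L,F)$. For a $G$-module $V$ and $g\in G$, write $V_g=V/(g-1)V$.

\begin{definition}\label{def:unbalanced}
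Let $p$ be an odd prime, $k\geq1$, and $M=(\Z/p^k\Z)[X]$. We call $L$
\emph{$p^k$-unbalanced} if there are a $G$-submodule $V\subseteq M$ and an
element $g\in G$ of $p$-power order such that
\begin{itemize}
\item $V$ and $V_g$ are free over $\Z/p^k\Z$, and
\item the kernel of $V_g\to M_g$ contains an element $x$ of order $p^k$.
\end{itemize}
\end{definition}

The first condition is automatic for $k=1$. The definition does not depend on
$F$, because elements of $p$-power order lift to elements of $p$-power order.

\begin{thmP}
Let $m\geq1$ be odd, and suppose that $L$ is $p^k$-unbalanced for every prime
power $p^k>1$ that exactly divides $m$. Then $\Sha$ has unbounded $2m$-rank
over $L$. The curves in Definition \ref{def:unbounded} can be chosen so that
$\rk E(L)$ is bounded by a constant depending only on $L$.
\end{thmP}

\begin{remark}\label{rem:limits}
In Definition \ref{def:unbalanced} the element $g$ must act non-trivially on
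$X$. So for odd $p$, Theorem P says nothing unless $p$ divides the degree of
the Galois closure of $L$. In particular, we do not settle the problem over
$\Q$. Nor do we treat every field of degree divisible by $p$.
\end{remark}

In \S\ref{sec:prelim} we state the duality formula that we need and construct
the elliptic curves. Their ranks are bounded in \S\ref{sec:rank}. In
\S\ref{sec:selmer} we bound their Selmer groups from below and prove Theorem P.
Theorems C, D and S are deduced in \S\ref{sec:examples}.

\section{Selmer groups and Tate curves}\label{sec:prelim}

\begin{notation}\label{not:main}
From now on, $F$ is the Galois closure of $L(\sqrt{-1})$ over $\Q$, and
$G=\Gal(F/\Q)$. We fix a finite set $S$ of places of $\Q$ that contains
$\infty$, the primes dividing $2|G|$, and the primes that ramify in $F$. We
take it so large that the ring of $S$-integers of every subfield of $F$ is a
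principal ideal domain. These choices depend only on $L$.
\end{notation}

\subsection{The duality formula}
Let $B$ be a finite Galois module over $\Q$, with Cartier dual $B^*$. Suppose
that subgroups $\cL_v\subseteq H^1(\Q_v,B)$ are given for all places $v$, and
that $\cL_v$ is the unramified subgroup for almost all $v$. Let
$\Sel(B)\subseteq H^1(\Q,B)$ consist of the classes that lie in $\cL_v$ for
all $v$. Define $\Sel(B^*)$ in the same way, using the annihilators
$\cL_v^\perp$ under local Tate duality. Both groups are finite, and the formula
of Greenberg and Wiles \cite[Theorem 8.7.9]{NSW} states that
\begin{equation}\label{eq:GW}
\frac{|\Sel(B)|}{|\Sel(B^*)|}=
\frac{|H^0(\Q,B)|}{|H^0(\Q,B^*)|}\prod_v\frac{|\cL_v|}{|H^0(\Q_v,B)|}.
\end{equation}
The factor at a finite place $v$ is $1$ if $\cL_v$ is the unramified subgroup.

\subsection{Tate curves}
We refer to \cite[Chapter V]{Sil} for Tate's uniformisation.

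\begin{lemma}\label{lem:tate}
Let $q$ be an odd prime, $K/\Q_q$ a finite extension, and $E=\Gm/\tau^\Z$ a
Tate curve over $K$.
\begin{enumerate}
\item The image of $H^1(K,\mu_n)\to H^1(K,E[n])$ is the image of the Kummer map
$E(K)\to H^1(K,E[n])$. If $\tau$ is an $n$-th power in $K$, then
$E[n]\cong\mu_n\oplus\Z/n\Z$.
\item Suppose that $\tau$ is a square in $K$. Let $T$ be a point of order $2$,
and let $\phi:E\to E/\langle T\rangle$ be the quotient map, with dual
$\hat\phi$. If $T$ has non-singular reduction, then $\hat\phi$ is surjective on
$K$-points. If $T$ reduces to the node, then $\phi$ is surjective on
$K$-points, and the Kummer map $E(K)\to H^1(K,\ker\hat\phi)$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $K^\times\to E(K)$ is surjective and is compatible with the Kummer maps
of $\Gm$ and $E$. An $n$-th root of $\tau$ generates a complement to $\mu_n$ in
$E[n]$. This gives (1).

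If $T$ has non-singular reduction, then it is the class of $-1$. In that case
$\hat\phi$ is the projection $\Gm/\tau^{2\Z}\to\Gm/\tau^\Z$, which is
surjective on $K$-points. Otherwise $T$ is the class of a square root
$\sigma\in K$ of $\tau$, and $\phi$ is the projection
$\Gm/\tau^\Z\to\Gm/\sigma^\Z$. Then $\hat\phi$ is induced by squaring and has
kernel $\mu_2$. Its Kummer map is the natural surjection
$K^\times/\tau^\Z\to K^\times/K^{\times2}$.
\end{proof}

\subsection{A family of elliptic curves}
We use the following consequence of Brun's sieve; see \cite[Chapter 10]{HR}.
There is an absolute constant $c_0$ with this property: if $f_1,f_2\in\Z[z]$
are non-proportional polynomials of degree one, and no prime divides all values
of $f_1f_2$, then $f_1(z)f_2(z)$ has at most $c_0$ prime factors for infinitely
many integers $z$.

\begin{proposition}\label{prop:curves}
Let $m$ be odd, and let $Q_1,Q_2$ be disjoint finite sets of primes
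$q\equiv1\pmod4$ that do not divide $m$. Put $Q=Q_1\cup Q_2$. There are
infinitely many integers $\lambda$ for which the curve
\[
E:\quad y^2=x(x-1)(x-\lambda)
\]
has the following properties.
\begin{enumerate}
\item It has at most $c_0$ primes of bad reduction outside $Q\cup\{2\}$.
\item For $q\in Q$, it is a Tate curve over $\Q_q$ whose parameter is a $2m$-th
power.
\item The point $(\lambda,0)$ reduces to the node at every $q\in Q$. The point
$(0,0)$ reduces to the node at $q\in Q_1$, and has non-singular reduction at
$q\in Q_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Impose the congruences $\lambda\equiv2\pmod4$ and
\[
\lambda\equiv16q^m \pmod{q^{m+1}}\quad(q\in Q_1),\qquad
\lambda\equiv1+16q^m \pmod{q^{m+1}}\quad(q\in Q_2).
\]
The reduction of $E$ is $y^2=x^2(x-1)$ at $q\in Q_1$, and $y^2=x(x-1)^2$ at
$q\in Q_2$. This proves (3). In both cases the reduction is split
multiplicative, since $-1$ is a square modulo $q$. For $q\in Q$ we have
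\[
j(E)^{-1}=\frac{\lambda^2(\lambda-1)^2}{256(\lambda^2-\lambda+1)^3}
\in q^{2m}(1+q\Z_q).
\]
The Tate parameter lies in the same coset of $1+q\Z_q$. It is therefore a
$2m$-th power, as $q\nmid2m$. This proves (2).

The solutions of the congruences are $\lambda=\lambda_0+Dz$ with $z\in\Z$,
where $D=4\prod_{q\in Q}q^{m+1}$. Put
\[
f_1(z)=\frac{\lambda}{2\prod_{q\in Q_1}q^m},\qquad
f_2(z)=\frac{\lambda-1}{\prod_{q\in Q_2}q^m}.
\]
These are non-proportional polynomials of degree one in $\Z[z]$, and their
values are prime to $D$. For a prime $\ell\nmid D$ we can choose $z$ with
$\lambda\equiv2\pmod\ell$, and then $\ell\nmid f_1(z)f_2(z)$. So the sieve
applies. Since the discriminant of $E$ is $16\lambda^2(\lambda-1)^2$, it gives
(1) for infinitely many $z$.
\end{proof}

\section{Ranks over the Galois closure}\label{sec:rank}

We keep Notation \ref{not:main}. Our aim is to choose $Q_1$ and $Q_2$, as large
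as we please and with prescribed Frobenius elements of odd order, so that the
curves of Proposition \ref{prop:curves} have bounded rank over $F$. The descent
uses a single $2$-isogeny and its dual. It therefore involves residue symbols
only between a prime above $Q_1$ and a prime above $Q_2$, and never between two
conjugate primes of $F$.

Let $Q_1,Q_2$ be disjoint finite sets of primes outside $S$, with union $Q$.
For $a=1,2$, let $W_a\subseteq F^\times/F^{\times2}$ be the group of classes
that have even valuation at all primes not above $S\cup Q$, and that are
squares at all primes above $Q_a$.

\begin{lemma}\label{lem:primes}
There is a constant $c_1$, depending only on $L$, with the following property.
Let $g_1,\ldots,g_s$ be elements of odd order in $G$, repetitions being
allowed. Then there are $2s$ distinct primes $q_1,\ldots,q_s,q_1',\ldots,q_s'$
outside $S$ such that
\begin{enumerate}
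\item $g_i$ is the Frobenius element of a prime of $F$ above $q_i$, and also of
one above $q_i'$;
\item for $Q_1=\{q_1,\ldots,q_s\}$ and $Q_2=\{q_1',\ldots,q_s'\}$, both $W_1$
and $W_2$ have dimension at most $c_1$ over $\F_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Chebotarev's theorem, choose distinct primes $q_i\notin S$ and primes
$\fq_i\mid q_i$ of $F$ with Frobenius element $g_i$. Put
$C_i=\langle g_i\rangle$. In the $S$-integers of $F^{C_i}$, choose a generator
$\pi_i$ of the prime below $\fq_i$. That prime is inert in $F$. So for
$\sigma\in G/C_i$, the element $\sigma\pi_i$ has valuation $1$ at
$\sigma\fq_i$, and valuation $0$ at every other prime of $F$ not above $S$.
Hence the elements
\[
\sigma\pi_i\qquad(1\leq i\leq s,\ \sigma\in G/C_i)
\]
form a basis of a subspace $\Pi$ of $F^\times/F^{\times2}$, and $G$ permutes
this basis.

The field $F'=F(\sqrt\Pi)$ is Galois over $\Q$, and Kummer theory identifies
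$\Gal(F'/F)$ with $\Hom(\Pi,\pm1)$ as a $G$-module. Let $n_j\in\Gal(F'/F)$ be
the element that takes the value $-1$ on $\pi_j$ and $1$ on the rest of the
basis. Let $d_j$ be the order of $g_j$. As $d_j$ is odd and $\Gal(F'/F)$ is a
$2$-group, $g_j$ has a lift $\tilde g_j\in\Gal(F'/\Q)$ of order $d_j$. This
lift commutes with $n_j$, because $g_j$ permutes the basis and fixes $\pi_j$.

Now choose distinct primes $q_j'\notin S\cup Q_1$ such that some prime of $F'$
above $q_j'$ has Frobenius element $\tilde g_jn_j$. Let $\fq_j'$ be the prime
of $F$ below it. Its Frobenius element in $G$ is $g_j$, which proves (1). Its
Frobenius element in $\Gal(F'/F)$ is $(\tilde g_jn_j)^{d_j}=n_j$. Applying
elements $\rho\in G$, we find that
\begin{equation}\label{eq:symbols}
\sigma\pi_i\text{ is a non-square at }\rho\fq_j'
\iff i=j\text{ and }\sigma C_i=\rho C_i.
\end{equation}

Let $U$ be the group of $S$-units of $F$ modulo squares. Since the $S$-class
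group is trivial, $U$ consists of all classes that have even valuation at every
prime not above $S$.

A class in $W_2$ has even valuation at every prime not above $S\cup Q_1$, so
$W_2\subseteq U\times\Pi$. By \eqref{eq:symbols}, $W_2$ meets $\Pi$ trivially.
Thus $\dim W_2\leq\dim U$.

Next, let $\xi\in W_1$ be a square at all places above $S$. The quadratic
Hilbert symbol $(\xi,\sigma\pi_i)_w$ is trivial for $w$ above $S\cup Q_1$,
since $\xi$ is a square there. It is trivial for $w$ not above $S\cup Q$, since
both entries have even valuation and the residue characteristic is odd. By
\eqref{eq:symbols}, the product of the symbols above $Q_2$ is $(-1)^e$, where
$e$ is the valuation of $\xi$ at $\sigma\fq_i'$. The product formula shows that
$e$ is even. This holds for all $i$ and $\sigma$, so $\xi\in U$. Therefore
\[
\dim W_1\leq\dim U+\sum_{w\mid S}\dim F_w^\times/F_w^{\times2},
\]
and we may take the right hand side as $c_1$.
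\end{proof}

Elements of odd order fix $\sqrt{-1}$, so all the primes in Lemma
\ref{lem:primes} are congruent to $1$ modulo $4$.

\begin{proposition}\label{prop:rank}
Let $Q_1,Q_2$ be as in Lemma \ref{lem:primes}, and let $E$ be a curve as in
Proposition \ref{prop:curves} for these sets. Then
\[
\rk E(F)\leq 2c_1+2c_0[F:\Q].
\]
\end{proposition}

\begin{proof}
Let $\phi:E\to E'$ be the isogeny with kernel $\langle(0,0)\rangle$. As
$\hat\phi\phi=2$, we have
\[
\rk E(F)\leq\dim E(F)/\hat\phi E'(F)+\dim E'(F)/\phi E(F).
\]
The Kummer maps embed both quotients in $F^\times/F^{\times2}$, and their
images have even valuation at all odd primes of good reduction. By Lemma
\ref{lem:tate}(2) and Proposition \ref{prop:curves}(3), the first image
consists of squares at the primes above $Q_2$, and the second consists of
squares at the primes above $Q_1$.

At most $c_0[F:\Q]$ primes of $F$ lie above bad primes of $E$ outside
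$S\cup Q$. Requiring even valuation at these cuts out subspaces of the two
images of codimension at most $c_0[F:\Q]$. These subspaces lie in $W_2$ and
$W_1$, respectively.
\end{proof}

\section{Selmer classes from coinvariants}\label{sec:selmer}

Let $L$ and $m$ satisfy the hypothesis of Theorem P. For each prime $p\mid m$,
fix data as in Definition \ref{def:unbalanced}, and call the group element
$g(p)$. By Remark \ref{rem:limits}, all primes dividing $m$ belong to $S$.

Let $t$ be a positive integer. Apply Lemma \ref{lem:primes} to the list that
consists of $t$ copies of each $g(p)$ and $t$ copies of the identity. We call
$g_i$ the \emph{label} of $q_i$ and of $q_i'$. For each $q\in Q$, choose a
decomposition group whose Frobenius element in $G$ is the label of $q$. Let $E$
be any of the curves given by Proposition \ref{prop:curves}. Let $\Sigma$
consist of $S$ and the bad primes of $E$ outside $Q$, so that
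$|\Sigma|\leq|S|+c_0$.

In this section, \emph{bounded} means bounded in terms of $L$ and $m$ alone.
The positive constants implied by $\gg$ and $\asymp$ also depend only on $L$
and $m$. In particular, they do not depend on $t$ or on $E$.

\begin{proposition}\label{prop:selmer}
Let $p^k>1$ exactly divide $m$. Then
\[
|p^{k-1}\Sel_{p^k}(E/L)|\gg p^{2t}.
\]
\end{proposition}

\begin{proof}
Let $V\subseteq M$, $g=g(p)$ and $x\in V_g$ be the chosen data, and put
$B=E[p^k]\otimes V$. This is a free $\Z/p^k\Z$-module of bounded order, and it
is unramified outside $\Sigma\cup Q$.

\emph{The local conditions.}
Let $q\in Q$ have label $h$. Over $\Q_q$, Lemma \ref{lem:tate}(1) gives a
decomposition $B=V(1)\oplus V$, where $V(1)=\mu_{p^k}\otimes V$. The module $V$
is unramified at $q$, and evaluation at Frobenius identifies the unramified
subgroup of $H^1(\Q_q,V)$ with $V_h$. Put $x_q=x$ if $h=g$, and $x_q=0$
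otherwise. Define
\[
\cL_q=H^1(\Q_q,V(1))\oplus\langle x_q\rangle.
\]
Put $\cL_v=0$ for $v\in\Sigma$, and let $\cL_v$ be the unramified subgroup at
all remaining places.

Since $E[p^k]$ is free over $\Z/p^k\Z$, the module $B$ embeds in
$E[p^k]\otimes M$. Together with Shapiro's lemma, this gives a map
\[
\iota:H^1(\Q,B)\longrightarrow H^1(\Q,E[p^k]\otimes M)=H^1(L,E[p^k]).
\]
We claim that
\begin{equation}\label{eq:into}
\iota(\Sel(B))\subseteq\Sel_{p^k}(E/L).
\end{equation}
The classes in question are trivial above $\Sigma$. At a prime not above
$\Sigma\cup Q$ they are unramified, and hence lie in the Kummer image, because
$E$ has good reduction there and the residue characteristic is not $p$. Let
$q\in Q$ have label $h$. The class $x_q$ maps to zero in
$M_h\subseteq H^1(\Q_q,M)$, by the choice of $x$. So $\cL_q$ maps into
\[
H^1(\Q_q,\mu_{p^k}\otimes M)=\bigoplus_{w\mid q}H^1(L_w,\mu_{p^k}),
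\]
and \eqref{eq:into} follows from Lemma \ref{lem:tate}(1).

\emph{The local factors.}
To obtain classes of order $p^k$, we compare $B$ with $B'=pB$, in the manner of
the theory of core ranks in \cite{MR}. (For $k=1$ we have $B'=0$.) Let
$\cL_v'\subseteq H^1(\Q_v,B')$ be the preimage of $\cL_v$. Note that under an
inclusion of unramified modules, a class is unramified if and only if its image
is, since its restriction to inertia is a homomorphism. Thus $\cL_v'$ is the
unramified subgroup for $v\notin\Sigma\cup Q$. For $v\in\Sigma$ it is a
quotient of $H^0(\Q_v,B/B')$, and so has bounded order.

Let $q\in Q$ have label $h$. The local Euler characteristic formula and local
duality give
\[
|H^1(\Q_q,V(1))|=|H^0(\Q_q,V(1))|\cdot|V_h|=|H^0(\Q_q,B)|,
\]
where we have used $|V_h|=|V^h|$. The same holds with $pV$ and $B'$ in place of
$V$ and $B$. So the factor at $q$ in \eqref{eq:GW} for $B$ is the order of
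$x_q$. The factor for $B'$ is the order of the preimage of $\langle x_q\rangle$
in $H^1(\Q_q,pV)$. This preimage consists of unramified classes, so it lies in
$(pV)_h$.

The module $V_h$ is free over $\Z/p^k\Z$. If $h=g$, this is part of the
hypothesis. Otherwise $h$ has order prime to $p$, and $V_h$ is isomorphic to a
direct summand of $V$. Since $V$ is free, $pV\cong V/p^{k-1}V$, and the map
$(pV)_h\to V_h$ is identified with
\[
V_h/p^{k-1}V_h\xrightarrow{\ p\ }V_h.
\]
It is therefore injective with image $pV_h$. As $x$ has order $p^k$, we have
$\langle x\rangle\cap pV_g=\langle px\rangle$. We conclude that the factors at
$q$ for $B$ and $B'$ are $p^k$ and $p^{k-1}$ if $h=g$, and are both $1$
otherwise.

\emph{The comparison.}
Exactly $2t$ primes have label $g$. The global terms in \eqref{eq:GW}, and the
factors at the boundedly many places of $\Sigma$, are all $\asymp1$. Dividing
the formula for $B$ by the formula for $B'$ gives
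\begin{equation}\label{eq:ratio}
\frac{|\Sel(B)|}{|\Sel(B')|}\asymp
p^{2t}\,\frac{|\Sel(B^*)|}{|\Sel((B')^*)|}.
\end{equation}
The surjection $p:B\to B'$ takes $\cL_v$ into $\cL_v'$, since
$p\cL_v\subseteq\cL_v$. Its dual is an injection $(B')^*\to B^*$ that takes
$(\cL_v')^\perp$ into $\cL_v^\perp$. The induced map
$\Sel((B')^*)\to\Sel(B^*)$ has kernel of order at most $|B|$. Hence the right
hand side of \eqref{eq:ratio} is $\gg p^{2t}$.

By the definition of the $\cL_v'$, the kernel of $\Sel(B)\to H^1(\Q,B/pB)$ is
the image of $\Sel(B')$. So the image $I$ of $\Sel(B)$ in $H^1(\Q,B/pB)$ has
order $\gg p^{2t}$. Finally, multiplication by $p^{k-1}$ embeds $B/pB$ in
$E[p^k]\otimes M$. The induced map on $H^1(\Q,-)$ has bounded kernel, and it
takes $I$ onto $p^{k-1}\iota(\Sel(B))$. The proposition now follows from
\eqref{eq:into}.
\end{proof}

\begin{proof}[Proof of Theorem P]
By Proposition \ref{prop:rank}, $\rk E(L)\leq\rk E(F)$ is bounded in terms of
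$L$ alone. So for $p^k>1$ exactly dividing $m$, the first term of the exact
sequence
\[
0\longrightarrow E(L)/p^kE(L)\longrightarrow\Sel_{p^k}(E/L)
\longrightarrow\Sha(E/L)[p^k]\longrightarrow0
\]
has bounded order. Proposition \ref{prop:selmer} gives
$|p^{k-1}(\Sha(E/L)[p^k])|\gg p^{2t}$. The dimension of this $\F_p$-vector
space is the number of cyclic factors of order $p^k$ in $\Sha(E/L)[p^k]$.
Given $r$, it follows that $\Sha(E/L)$ contains $(\Z/m\Z)^r$ as soon as $t$ is
large enough in terms of $L$, $m$ and $r$.

To gain the factor $2$, we pass to an isogenous curve, as in \cite{Kra}. Let
$\psi:E\to E''$ have kernel $\langle(\lambda,0)\rangle$. The curves $E$ and
$E''$ have the same rank over $L$, and the odd parts of their
Tate--Shafarevich groups are isomorphic. Consider the classes in
$\Q^\times/\Q^{\times2}$ that are products of primes in $Q$ and are squares at
all places of $\Sigma$. Since $|Q|\geq2t$, they form a group of order
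$\gg2^{2t}$. This group maps with bounded kernel to
$L^\times/L^{\times2}=H^1(L,\ker\hat\psi)$.

Its image lies in $\Sel_{\hat\psi}(E''/L)$. Indeed, the classes are trivial
above $\Sigma$ and unramified outside $\Sigma\cup Q$. Above $Q$ there is no
condition, by Lemma \ref{lem:tate}(2) and Proposition \ref{prop:curves}(3). The
quotient of $\Sel_{\hat\psi}(E''/L)$ by $E(L)/\hat\psi E''(L)$, a group of
bounded order, embeds in $\Sha(E''/L)[2]$. So $|\Sha(E''/L)[2]|\gg2^{2t}$.

For large $t$, therefore, $\Sha(E''/L)$ contains $(\Z/2m\Z)^r$. This holds for
infinitely many $\lambda$. Since $j(E'')$ is a non-constant rational function
of $\lambda$, infinitely many $j$-invariants occur.
\end{proof}

\section{Examples}\label{sec:examples}

It remains to verify Definition \ref{def:unbalanced} for the fields in the
introduction. In each case $V$ will be the image of an injective map of
permutation modules. Then $V$ and $V_g$ are automatically free over
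$\Z/p^k\Z$, with $V_g$ having a basis indexed by the $g$-orbits. We will use
repeatedly that the sum of the elements of a $g$-orbit in $X$ vanishes in $M_g$
if the length of the orbit is divisible by $p^k$.

\begin{example}\label{ex:subfield}
Let $K$ be a subfield of $L$. Suppose that $g\in\Gal(F/K)$ has $p$-power order,
and that all its orbits on $\Hom_K(L,F)$ have length divisible by $p^k$. Then
$L$ is $p^k$-unbalanced.

To see this, put $Y=\Hom(K,F)$, and embed $V=(\Z/p^k\Z)[Y]$ in $M$ by sending
each embedding of $K$ to the sum of its extensions to $L$. Let $x\in V_g$ be
the class of the inclusion $K\subseteq F$. It has order $p^k$. Its image in
$M_g$ is the sum of the elements of $\Hom_K(L,F)$, which is zero.
\end{example}

\begin{proof}[Proof of Theorem S]
Let $p^k>1$ exactly divide $m$. A product of $n/p^k$ disjoint cycles of length
$p^k$ lies in $A_n$, as $p$ is odd. Lift it to an element of $p$-power order in
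$G$, and apply Example \ref{ex:subfield} with $K=\Q$. Theorem P gives the
result.
\end{proof}

\begin{proof}[Proof of Theorem D]
For $p=2$, apply Theorem P with $m=1$. Let $p$ be odd. The set $\Hom_K(K',F)$
is a transitive $\Gal(F/K)$-set whose size is a power of $p$ greater than $1$.
A Sylow $p$-subgroup of $\Gal(F/K)$ therefore acts transitively on it, and so
contains an element $g$ without fixed points. Then $g$ has no fixed points on
$\Hom_K(L,F)$ either, so all its orbits there have length divisible by $p$.
Example \ref{ex:subfield} and Theorem P prove the first assertion.

If $[L:\Q]=p^e$, take $K=\Q$ and $K'=L$. If $L/\Q$ is Galois of degree
divisible by $p$, take $K'=L$ and let $K$ be the fixed field of an element of
order $p$. Finally, maximal subgroups of soluble groups have prime power index.
So if $L$ has soluble Galois closure, then every step in a maximal chain of
subfields of $L$ has prime power degree. If $p\mid[L:\Q]$, one of these degrees
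is a power of $p$.
\end{proof}

In degree prime to $m$, the submodule comes from a field that is not contained
in $L$, namely $\Q(\theta_1)$.

\begin{proof}[Proof of Theorem C]
Put $n=m+2$. The field $L$ is the fixed field of the stabiliser of
$\{\theta_1,\theta_2\}$ in $S_n$. So $X$ is the set of two-element subsets of
$\{1,\ldots,n\}$, on which $G$ acts through $S_n$. Its size is $(m+1)(m+2)/2$,
which is coprime to the odd number $m$.

Let $p^k>1$ exactly divide $m$, and consider the $S_n$-equivariant map
\[
\Phi:(\Z/p^k\Z)^n\longrightarrow M,\qquad e_i\longmapsto\sum_{j\neq i}\{i,j\}.
\]
The coefficient of $\{i,j\}$ in $\Phi(\sum_l b_le_l)$ is $b_i+b_j$. For
distinct $i,j,l$ we have $2b_i=(b_i+b_j)+(b_i+b_l)-(b_j+b_l)$, so $\Phi$ is
injective. Let $V$ be its image.

Let $g\in S_n$ fix $1$ and $2$, and permute the other $m$ letters in cycles of
length $p^k$. The class $x$ of $\Phi(e_1-e_2)$ in $V_g$ is the difference of
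two distinct basis vectors, so it has order $p^k$. On the other hand,
\[
\Phi(e_1-e_2)=\sum_{j=3}^n\{1,j\}-\sum_{j=3}^n\{2,j\}.
\]
Each of these sums runs over a union of $g$-orbits of length $p^k$, so $x$ maps
to zero in $M_g$. Thus $L$ is $p^k$-unbalanced, and Theorem P applies.
\end{proof}

\begin{example}
Take $m=3$, so that $n=5$ and $[L:\Q]=10$, and let $g=(3\,4\,5)$. Identify $V$
with $\F_3^5$ by means of $\Phi$. Then $V_g$ has basis $e_1,e_2,e_3$, and $M_g$
has basis $\{1,2\}$, $\{1,3\}$, $\{2,3\}$, $\{3,4\}$. The map $V_g\to M_g$ is
\begin{align*}
e_1&\longmapsto\{1,2\}+3\{1,3\}=\{1,2\},\\
e_2&\longmapsto\{1,2\}+3\{2,3\}=\{1,2\},\\
e_3&\longmapsto\{1,3\}+\{2,3\}+2\{3,4\}.
\end{align*}
Its kernel is spanned by $e_1-e_2$.
\end{example}

\begin{remark}
If $L$ is $p^k$-unbalanced, then so is every finite extension $L'$ of $L$.
Indeed, the permutation module of $L$ embeds in that of $L'$, and one keeps $V$
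and $x$ and lifts $g$. So Theorems C, D and S remain true over all finite
extensions of the fields named in them.
\end{remark}

\end{document}
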